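\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title[The sharp order of subellipticity]{The sharp order of subellipticity of the $\db$-Neumann problem on a weakly $q$-convex/concave domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth weakly $q$-convex domain of $\C^n$ and any degree $k>q$, we prove that the supremum of the orders of subelliptic estimates is the reciprocal of the order of contact of the boundary with families of $k$-dimensional complex manifolds. The weights required by Khanh and Zampieri exist for every smaller order. A dual formula holds on the concave side. The formula can fail for $k=q$.
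\end{abstract}
\maketitle

\section{Introduction}

Let $D=\{r<0\}$ be a bounded domain of $\C^n$ with smooth boundary, endowed with a smooth hermitian metric, and let $z_o\in\partial D$. For a $(0,k)$-form $u$ put $Q(u)=\|\db u\|^2+\|\db^*u\|^2+\|u\|^2$. By the work of Kohn and Nirenberg \cite{KN65}, the solution of the $\db$-Neumann problem gains $2\epsilon$ derivatives near $z_o$ as soon as the following estimate is available.

\begin{Def}
A subelliptic estimate of order $\epsilon\in(0,1]$ holds at $z_o$ in degree $k$ if $\|u\|_\epsilon^2\lesssim Q(u)$ for all smooth $(0,k)$-forms $u\in D_{\db^*}$ supported in a fixed neighborhood of $z_o$.
\end{Def}

Our aim is to compute the best $\epsilon$ by means of an invariant which goes back to Catlin \cite{C83}.

\begin{Def}
A \emph{$k$-ball} of radius $\rho$ and center $f(0)$ is the image of a holomorphic map $f:\{\zeta\in\C^k:|\zeta|<\rho\}\to\C^n$ such that $f'(0)$ is an isometry and $\|f'-f'(0)\|\le\frac12$. We denote by $T_k\in[2,\infty]$ the supremum of the numbers $T$ for which there are $k$-balls $X_\nu$, with radii $\rho_\nu\to0$ and centers tending to $z_o$, such that $|r|\le\rho_\nu^T$ on $X_\nu$.
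\end{Def}

On pseudoconvex domains, subellipticity at points of finite type is due to Kohn \cite{K79} and Diederich--Forn\ae ss \cite{DF78} for real analytic boundaries, and to Catlin \cite{C87} for smooth ones. Catlin \cite{C83} also showed that $\epsilon\le1/T_k$ is necessary. The order produced by \cite{C87} is far smaller than $1/T_k$. In degree one, and again under pseudoconvexity, Khanh and Zampieri \cite{KZ12} proved that an estimate of order $\epsilon$ yields Catlin's weights for every smaller order.

Without pseudoconvexity, Kohn's multipliers were studied by Ho \cite{Ho85,Ho91} and by Pinton and Zampieri \cite{PZ12}, and Catlin's weights by Khanh and Zampieri \cite{KZ08}. We recall the setting of \cite{KZ08}. Let $\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of the Levi form. Suppose that, in a smooth orthonormal frame $L_1,\dots,L_n$ with $L_1,\dots,L_{n-1}$ tangential,
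\begin{equation}\label{qpc}
\sum_{j=1}^q\lambda_j-\sum_{j=1}^{q_o}r_{jj}\ge0\quad\text{on $\partial D$ near $z_o$.}
\end{equation}
Then $D$ is called $q$-pseudoconvex if $q>q_o$ and $q$-pseudoconcave if $q<q_o$. For $q_o=0$ (resp.\ $q_o=n-1$) we say weakly $q$-convex (resp.\ $q$-concave). For a weakly $k$-convex domain, the main theorem of \cite{KZ08} gives an estimate of order $\epsilon$ in degree $k$ under the following assumption: there are $c>0$, a neighborhood $U$ of $z_o$ and, for all small $\delta$, weights $\varphi\in C^2(\bar D\cap U)$ with
\begin{equation}\label{weights}
|\varphi|\le1,\qquad
\sideset{}{'}\sum_{|K|=k-1}\sum_{i,j}\varphi_{ij}u_{iK}\bar u_{jK}\ge
\begin{cases}0&\text{everywhere},\\ c\,\delta^{-2\epsilon}|u|^2&\text{where }r\ge-\delta.\end{cases}
\end{equation}
Such weights are constructed there for decoupled perturbations of a given domain. Our main result determines, up to the endpoint, for which $\epsilon$ the weights exist and for which $\epsilon$ the estimate holds.

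\begin{Thm}\label{main}
Let $1\le k\le n-1$ and assume that, for some $0<\theta<1$,
\begin{equation}\label{hyp}
\lambda_1+\dots+\lambda_{k-1}+\theta\lambda_k\ge0\quad\text{on $\partial D$ near $z_o$.}
\end{equation}
\begin{itemize}
\item[(i)] For every $0<\epsilon<1/T_k$ there are weights \eqref{weights}, and a subelliptic estimate of order $\epsilon$ holds at $z_o$ in degree $k$.
\item[(ii)] No estimate of order $\epsilon>1/T_k$ holds at $z_o$ in degree $k$.
\item[(iii)] On a domain which coincides with $\{r>0\}$ near $z_o$, estimates in degree $n-1-k$ hold for $\epsilon<1/T_k$ and fail for $\epsilon>1/T_k$.
\end{itemize}
In particular, subellipticity is equivalent to $T_k<\infty$.
\end{Thm}

\begin{Rem}
A weakly $q$-convex domain satisfies \eqref{hyp} for all $k>q$, and a pseudoconvex one for all $k$. Likewise (iii) covers a weakly $q$-concave domain in all degrees $<q$.
\end{Rem}

Part (ii) is a special case of a necessary condition which is valid for every $q_o$ and requires only one-sided contact. In \cite{KZ08} the corresponding bound is obtained for some explicit models.

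\begin{Thm}\label{nec}
Let $D$ be $q$-pseudoconvex at $z_o$ and let an estimate of order $\epsilon$ hold there in a degree $k$ with $q\le k\le n-1$. Let $X_\nu$ be $k$-balls with radii $\rho_\nu\to0$ and centers $z_\nu\to z_o$. If $r\le\rho_\nu^T$ on $X_\nu$ and $r(z_\nu)\ge-\rho_\nu^T$, then $T\le1/\epsilon$.
\end{Thm}

The two theorems also give the sharp order for a class of domains of mixed signature. Write $z=(z',z'',z_n)\in\C^{q_o}\times\C^{n-1-q_o}\times\C$.

\begin{Cor}\label{mixed}
Let $r=2\Re z_n-a(z')+b(z'')$ near $z_o=0$, where $a\ge0$ is plurisubharmonic and $a(0)=b(0)=0$. Use the metric in which $dz_1,\dots,dz_{n-1},\partial r$ are orthonormal. Assume that the slice $D\cap\{z'=0\}$ satisfies \eqref{hyp} in degree $p$, and let $T_p$ be its order of contact. Then estimates on $D$ in degree $q_o+p$ hold for $\epsilon<1/T_p$ and fail for $\epsilon>1/T_p$.
\end{Cor}

The range of $\theta$ in Theorem~\ref{main} cannot be enlarged.

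\begin{Thm}\label{counter}
There is a domain in $\C^4$, with boundary real analytic near $z_o$, such that $\lambda_1+\lambda_2\ge0$ near $z_o$ in the euclidean metric and $T_2\le12$, but no subelliptic estimate holds at $z_o$ in degree $2$.
\end{Thm}

This boundary contains no complex surface near $z_o$. Hence the assertion of \cite{PZ12}, that absence of complex $q$-manifolds in a real analytic weakly $q$-convex boundary gives subellipticity in degree $q$, needs a further hypothesis.

We do not decide whether the order $1/T_k$ itself is attained. Nor do we find the best order when $\theta=1$, or for a general bundle in \eqref{qpc}.

To prove Theorem~\ref{main}(i) we show that, when the weights do not exist, a conformal martingale travels far inside a thin strip around $\partial D$. We rescale it in an extremal chart, and prove that the limit is trapped in a complex manifold on which the limit of the rescaled $r$ vanishes. The duality between weights and martingales, or Jensen measures, is classical in the plurisubharmonic case (Gaveau \cite{G77}, Sibony \cite{S87}). The trapping theorem is modeled on \cite{DF78}.

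Section 2 collects some consequences of \eqref{qpc} and \eqref{hyp}, and Section 3 contains the results on martingales. Theorems \ref{main}, \ref{nec} and \ref{counter} are proved in Sections 4, 5 and 6.

\section{$q$-pseudoconvex/pseudoconcave domains}

We choose linear coordinates in which the metric at $z_o$ is euclidean. For a matrix $A=\sum e_j\otimes\bar e_j\ge0$ we write
\[
\ddb\varphi(A)=\sum\ddb\varphi(e_j,\bar e_j),\qquad|\partial\varphi|_A^2=\sum|\partial\varphi(e_j)|^2,
\]
and $f_*A=\sum df(e_j)\otimes\overline{df(e_j)}$ for holomorphic $f$. Fix numbers
\[
k-1+\theta<\kappa_1<\kappa<k,
\]
and set $\mathcal C_\kappa=\{A\ge0:\kappa\|A\|\le\tr A\}$, where $\|A\|$ is the largest eigenvalue. Nonzero elements of $\mathcal C_\kappa$ have rank $\ge k$.

\begin{Lem}
Under \eqref{hyp} we have, in a neighborhood of $z_o$ in $\C^n$,
\begin{equation}\label{levi}
\ddb r(A)\ge-C\big(|r|\tr A+|\partial r|_A(\tr A)^{1/2}\big),\qquad A\in\mathcal C_{\kappa_1}.
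\end{equation}
\end{Lem}

\begin{proof}
We may assume that $\tr A=1$ and that $|\partial r|_A$ is small. Let $A'$ be the projection of $A$ to $T^{1,0}\partial D$ at the nearest boundary point. The Levi form of $A'$ differs from $\ddb r(A)$ by $O(|r|+|\partial r|_A)$. Moreover $A'\in\mathcal C_{k-1+\theta}$ for the metric at that point. Finally, the left side of \eqref{hyp} is the minimum of the Levi form on $\{0\le A'\le1,\ \tr A'=k-1+\theta\}$.
\end{proof}

On a $q$-pseudoconvex domain, forms of degree $\ge q$ satisfy the basic estimate \cite[Section 3]{KZ08}
\begin{equation}\label{basic}
\sum_{j\le q_o}\|L_ju\|^2+\sum_{j>q_o}\|\bar L_ju\|^2\lesssim Q(u).
\end{equation}

\begin{Lem}\label{up}
On a $q$-pseudoconvex domain, an estimate of order $\epsilon$ in degree $k\ge q$ implies the same estimate in all higher degrees.
\end{Lem}

\begin{proof}
For $j>q_o$ let $\iota_j$ be contraction with $\bar L_j$. It preserves the boundary condition. Modulo terms of order zero, $\db\iota_j+\iota_j\db=\bar L_j$ and $\db^*\iota_j+\iota_j\db^*=0$. So $Q(\iota_ju)\lesssim Q(u)$ by \eqref{basic}. In degree $>q_o$ each coefficient of $u$ is, up to sign, a coefficient of some $\iota_ju$. We conclude by induction.
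\end{proof}

The concave side is handled by a theorem of Khanh.

\begin{Pro}[{\cite[Section 1.4 and Chapter 4]{Kh10}}]\label{dual}
Let $\{r<0\}$ be $q$-pseudoconvex at $z_o$ and $k\ge q$. An estimate of order $\epsilon$ holds at $z_o$ in degree $k$ on $\{r<0\}$ if and only if it holds in degree $n-1-k$ on $\{r>0\}$.
\end{Pro}

\section{The basic results on martingales}

We refer to \cite{RY} for stochastic calculus. A \emph{conformal martingale} is a continuous martingale $z_t=(z_t^j)$ such that all products $z^j_tz^l_t$ are martingales. Ours are bounded and have a \emph{covariance} $A_t\ge0$, defined by $d\langle z^j,\bar z^l\rangle_t=A_t^{jl}dt$. A holomorphic image $f(z_t)$ is again conformal, with covariance $f_*A_t$. For smooth real $\varphi$, the drift of $\varphi(z_t)$ is $\ddb\varphi(A_t)$. By the occupation formula,
\begin{equation}\label{occ}
|\partial\varphi|_{A_t}=0\quad\text{for a.e.\ $t$ such that }\varphi(z_t)=0.
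\end{equation}
Statements about paths are meant almost surely. The \emph{variance} of $z_t$ is $\mathbb E|z_\infty-z_0|^2=\mathbb E\int\tr A_t\,dt$. We call $z_t$ a \emph{$\kappa$-martingale} if $A_t\in\mathcal C_\kappa$.

\begin{Pro}\label{dualw}
Assume \eqref{hyp}. Suppose that there is a neighborhood $U$ of $z_o$ such that, for small $\delta$, all $\kappa$-martingales in $U\cap\{|r|\le\delta\}$ have variance $\le\delta^{2\epsilon}$. Then weights \eqref{weights} exist in a smaller neighborhood.
\end{Pro}

\begin{proof}
Let $\Omega=U\cap\{|r|<5\delta\}$. Let $v(z)$ be the supremum of the variances of the $\kappa$-martingales which start at $z$ and stay in a compact subset of $\Omega$. Then $0\le v\le(5\delta)^{2\epsilon}$. Translation of martingales shows that $v$ is lower semicontinuous.

Let $A\in\mathcal C_\kappa$, and let $Y$ be the exit point from a small ball centered at $0$ of the Brownian motion with covariance $A$. Then
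\[
v(z)\ge\mathbb E\,v(z+Y)+\mathbb E|Y|^2 .
\]
Indeed, let $v'<v$ be continuous. By compactness, the Brownian motion can be continued from $z+Y$ by a translate of one of finitely many martingales, with variance $>v'(z+Y)$. The inequality passes to a mollification $\tilde v$ of $v$, and Taylor's formula gives $\ddb\tilde v(A)\le-\tr A$. So $\varphi_0=-(5\delta)^{-2\epsilon}\tilde v$ satisfies, near $z_o$ and for $|r|<4\delta$,
\[
-1\le\varphi_0\le0,\qquad\ddb\varphi_0(A)\ge(5\delta)^{-2\epsilon}\tr A.
\]

By \eqref{levi}, $\ddb e^{r/\delta}(A)\ge-C\tr A$ where $r\le0$. Let $\chi$ be smooth, convex and nondecreasing, constant on $(-\infty,1]$, with $\chi'=1$ on $[2,\infty)$. The function $\varphi_0+10e^{r/\delta}$ is $>2$ for $r\ge-\delta$ and $<1$ for $r\le-3\delta$. Hence
\[
\varphi=c\big(\chi(\varphi_0+10e^{r/\delta})+10C|z|^2\big)
\]
extends smoothly to $r\le-3\delta$, and $|\varphi|\le1$ for small $c$. Its Hessian is $\ge0$ on $\mathcal C_\kappa$, and $\gtrsim\delta^{-2\epsilon}\tr A$ for $-\delta\le r\le0$. For a $k$-form $u$, the matrix $(\sum'_Ku_{iK}\bar u_{jK})$ has trace $k|u|^2$ and norm $\le|u|^2$ in the given metric. So it belongs to $\mathcal C_\kappa$ near $z_o$, and \eqref{weights} follows.
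\end{proof}

We say that a closed set $K$ is \emph{never entered} by $y_t$ if $y_t\in K$ implies $y_s\in K$ for all $s\le t$. The next lemma adapts the classical test for subharmonicity of a logarithm.

\begin{Lem}\label{noreturn}
Let $y_t$ be a conformal martingale with bounded covariance in a compact set. Let
\[
\Psi(y,\lambda)=\sum_{b\ge0}a_b(y)|\lambda|^{2b}\ge0
\]
be real analytic for $y$ near this set and small $\lambda\in\C$, with $a_0(y_t)\equiv0$. Suppose that there is $C$ such that, for every complex linear function $g$ and all sufficiently small $s>0$, the drift of $\Psi(y_t,se^{g(y_t)})$ is $\ge-C\Psi(y_t,se^{g(y_t)})$. Then each set $K_b=\{a_0=\dots=a_b=0\}$ is never entered.
\end{Lem}

\begin{proof}
This is clear for $b=0$. Assume it for $b-1$, so that the times spent in $K_{b-1}$ form an initial interval. On this interval the terms of index $<b$ vanish identically and have no drift, and $a:=a_b\ge0$. Letting $s\to0$, we get for a.e.\ $t$ in the interval
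\[
\ddb\big(a|e^{bg}|^2\big)(A_t)\ge-Ca|e^{bg}|^2.
\]
This holds simultaneously for a countable dense set of $g$, hence for all $g$. Where $a>0$ we take $b\,dg=-\partial a/a$ and obtain $\ddb\log a\,(A_t)\ge-C$. Thus, from any rational time at which $a>0$, the process $\log a(y_t)+Ct$ is a local submartingale as long as $y_t\in K_{b-1}\setminus K_b$. Being bounded above on finite intervals, it cannot reach $-\infty$.
\end{proof}

Taking $\Psi=|\lambda|^2|h(y)|^2$, we see that the zero set of a holomorphic map $h$ is never entered.

We now describe the situation which will arise after rescaling. Let $\B$ be the unit ball of $\C^n$, let $\pi:\B\to\C^n$ be holomorphic, and let $P$ be real analytic in $\B$. Put $B=\ddb P$ and $m(A)=\tr A-\kappa_1\|A\|$. We assume that, at every point and for $A\ge0$,
\begin{equation}\label{H}
m(\pi_*A)>0\quad\Longrightarrow\quad B(A)\ge0.
\end{equation}
Let $\mathcal M$ be a family of conformal martingales $\zeta_t$ in $\frac12\bar\B$ with
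\begin{equation}\label{M}
P(\zeta_t)=0,\qquad\tr A_t\le1,\qquad\pi_*A_t\in\mathcal C_\kappa .
\end{equation}
We call $\mathcal M$ \emph{stable} if, together with $\zeta$, it contains
\begin{itemize}
\item[(a)] for each $t_0$, almost all the conditional laws of $(\zeta_{t_0+t})_{t\ge0}$ given the path up to time $t_0$;
\item[(b)] $\zeta$ stopped on exit from a ball, for any center and all but countably many radii.
\end{itemize}

\begin{Thm}\label{trap}
Let $\mathcal M$ be stable and contain an element for which $\pi(\zeta_t)$ has positive variance. Then there are $\zeta\in\mathcal M$ and a complex submanifold $X\subset\{P=0\}$ such that $\zeta_0\in X$, and $\pi(\zeta_t)$, stopped when $\zeta_t$ first leaves $X$, has positive variance. There is a point of $X$ such that $\zeta$ can be taken in any prescribed neighborhood of it.
\end{Thm}

The difficulty is that $\pi(\zeta_t)$ may move only when $\zeta_t$ lies on a thin real submanifold, while $\zeta_t$ makes excursions from it along the fibers of $\pi$. Lemma~\ref{noreturn} will control these excursions. We need two more lemmas.

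\begin{Lem}\label{glaeser}
Near a point where $d\pi$ has rank $\ge k$, and for bounded $A\ge0$ with $\pi_*A\in\mathcal C_\kappa$, we have $B(A)\ge0$ and $|(\nabla B)(A)|^2\le CB(A)$. If $B(A)=0$, the range of $A$ lies in $\ker B$.
\end{Lem}

\begin{proof}
Choose $A_0$ such that $\pi_*A_0$ is a projection of rank $k$ at the given point. Then $m(\pi_*A_0)\ge c>0$ nearby. Move the base point of $A$ by $v$, replace $A$ by $A'=(1+N)A(1+N)^*$, and put $s=|v|+\|N\|$. Then $\pi_*A$ changes by $O(s(\tr\pi_*A)^{1/2}+s^2)$. As $m\ge c\tr$ on $\mathcal C_\kappa$, we get $m(\pi_*A')\ge-Cs^2$. Since $m$ is superadditive, \eqref{H} applies to $A'+C's^2A_0$ and gives $B(A')\ge-C''s^2$. So the smooth function $(v,N)\mapsto B(A')$ is $\ge0$ at the origin, and the square of its gradient there is $\le CB(A)$. The gradient in $N$ vanishes only if the range of $A$ lies in $\ker B$.
\end{proof}

In particular $P$ is plurisubharmonic along the fibers of $\pi$.

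\begin{Lem}\label{integrals}
Let $Z$ be a generic real analytic submanifold of a complex manifold $Y$. Let $\mathcal D\subset TZ$ be an involutive analytic subbundle containing $TZ\cap iTZ$. Then locally there is a holomorphic submersion $I$ on $Y$ whose level sets in $Z$ are the leaves of $\mathcal D$, with $\ker dI=\mathcal D+i\mathcal D$ along $Z$.
\end{Lem}

\begin{proof}
A full set of real first integrals of $\mathcal D$ consists of analytic CR functions. Let $I$ be their holomorphic extension. For $a,b\in TZ$ the vectors $dI(a)$ and $dI(b)$ are real. Hence $dI(a+ib)=0$ exactly when $a,b\in\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trap}]
\emph{Step 1: a minimal manifold.}
To $\zeta\in\mathcal M$ we attach the measure
\[
\mu(S)=\mathbb E\int1_S(\zeta_t)\tr\pi_*A_t\,dt.
\]
Consider the pairs $(\zeta,Z)$ in which $\mu\neq0$, and $Z$ is a real analytic submanifold, closed in an open set containing the paths, which carries $\mu$. For instance $Z=\B$ is allowed. Choose a pair with $\dim Z$ minimal.

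We can \emph{localize} at any point of $\operatorname{supp}\mu$. That is, by (a) and (b) we can replace $\zeta$ by an element of $\mathcal M$ which starts at a deterministic point, stays in a small ball around the given point, and still has $\mu\ne0$ carried by $Z$.

An analytic function on $Z$ which vanishes on $\operatorname{supp}\mu$ near one of its points vanishes on $Z$ near that point. Otherwise, take a nearby point of $\operatorname{supp}\mu$ where its order of vanishing $j$ is least. Some derivative of order $j-1$ defines there a hypersurface of $Z$ which carries $\mu$, against minimality. Consequently, by localizing, we may assume that any given finite set of analytic matrices on $Z$ has constant rank. The same holds for holomorphic matrices on a complex manifold in which $Z$ is generic. We shall do so without further mention.

We localize at a point where $d\pi$ has rank $\ge k$. Since $P(\zeta_t)=0$, we have $B(A_t)=0$ for a.e.\ $t$. Put $W=T^{1,0}Z\cap\ker B$. By Lemma~\ref{glaeser} and \eqref{occ}, for a.e.\ $t$,
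\begin{equation}\label{alt}
\text{either $\zeta_t\in Z$ and $\operatorname{range}A_t\subset W$,}\quad\text{or $\operatorname{range}A_t\subset\ker d\pi$.}
\end{equation}
As $\mu\ne0$, we may assume that $d\pi|_W$ has rank $\ge k$ everywhere. So at each point of $Z$ there is $A_0$, with range in $W$, such that $\pi_*A_0$ is a projection of rank $k$. By \eqref{H} there is $c>0$ such that, at all nearby points of $\B$,
\begin{equation}\label{open}
B(A)\ge0,\quad B(A)+cB(e,\bar e)\ge0\qquad(A\ge0\text{ close to }A_0,\ |e|\le1).
\end{equation}

\emph{Step 2: $TZ\subset\ker B$.}
Let $\mathcal D=TZ\cap\ker B$, a real subbundle. By \eqref{open}, the first derivatives of $B$ vanish on $\ker B\times\ker B$ at the points of $Z$. Let $\omega=i\ddb P$, let $V,V'$ be extensions of sections of $\mathcal D$, and let $V''$ be any vector field. On $Z$ the identity $d\omega=0$ reduces to
\[
\omega([V,V'],V'')=(\nabla_{V''}\omega)(V,V')=0 .
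\]
So $\mathcal D$ is involutive.

Consider the graph $\Lambda=\{(\zeta,\xi):\xi=\partial P(\zeta)\}\subset\C^{2n}$. Its complex tangent space is the lift of $\ker B$. We identify $Z$ with its lift to $\Lambda$. This is a CR manifold with complex tangent space $W$, and hence it is generic in a complex manifold $Y\subset\C^{2n}$.

By It\^o's formula and Lemma~\ref{glaeser}, $y_t=(\zeta_t,\partial P(\zeta_t))$ is a conformal martingale: the terms in $d\bar\zeta$ and the drift $(\nabla B)(A_t)$ vanish. It never enters $Y$. Therefore it starts in $Y$, and we may stop it when it first leaves $Y$ without changing $\mu$.

Let $I$ be given by Lemma~\ref{integrals}, and put $E=\xi-\partial P(\zeta)$ on $Y$. At a point of $Z$, a complex tangent line of $Y$ is annihilated by $dE$ if and only if it lies in $\ker dI$. Indeed, let $a,b\in TZ$. Then $a+ib$ and $i(a+ib)$ are both tangent to $\Lambda$ exactly when $ia$ and $ib$ are, that is, when $a,b\in\mathcal D$.

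Choose holomorphic coordinates on $Y$ in which the fibers of $(\pi,I)$ are parallel to a subspace $H$. Let $\Psi(y,\lambda)$ be the mean of
\[
P(y+\lambda v)-P(y)+|E(y+\lambda v)|^2
\]
over the unit ball of $H$. Since $P$ is plurisubharmonic along $H$, $\Psi$ dominates the mean of $|E|^2$.

The conformal martingale $y_t+se^{g(y_t)}v$ has the same image under $\pi$ as $y_t$. Let $A'$ be the covariance of its $\zeta$-component. For small $s$ it is bounded independently of $g$, and Lemma~\ref{glaeser} bounds the drift of $P+|E|^2$ from below by
\[
B(A')-C|E|\,|(\nabla B)(A')|\ge-C'|E|^2.
\]
As $P(y_t)=0$ and $E(y_t)=0$, Lemma~\ref{noreturn} applies to $\Psi$. At a point where $E=0$, the coefficient $a_1$ is a positive combination of the trace of $B$ on $H$ and of $|dE|_H|^2$. It vanishes on $Z$. So $dE|_H=0$ along the path, up to its last visit to $Z$.

Consider the space of complex directions annihilated by both $d\pi$ and $dE$. It equals $H$ on $Z$, so its dimension is $\le\dim H$ nearby. Hence it equals $H$ along that part of the path. By \eqref{occ}, $dE$ annihilates the range of the covariance of $y_t$. So in both cases of \eqref{alt} this range lies in $\ker dI$. Thus $I(y_t)$ is constant up to the last visit to $Z$, and $\mu$ is carried by one leaf of $\mathcal D$. By minimality, $\mathcal D=TZ$.

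\emph{Step 3: the leading term of $P$.}
Now $E=0$ and $dE=0$ along $Z$. So $Y$ projects biholomorphically onto a complex manifold $X\subset\B$ in which $Z$ is generic, and $B=0$ on $TX$ along $Z$. The holomorphic form $\xi\cdot d\zeta$ on $X$ agrees with $\partial P$ to second order along $Z$. Its differential vanishes at the points of $Z$, hence identically. For a suitable primitive $h$, the function $P_1=P-2\Re h$ on $X$ vanishes along $Z$ to order at least $3$.

Suppose that $P_1\not\equiv0$. In real analytic coordinates $(u,x)$ on $X$ with $Z=\{x=0\}$, write
\[
P_1=F(u,x)+\tilde F(u,x)+O(|x|^{a+2}),
\]
where $F\ne0$ and $\tilde F$ are homogeneous in $x$ of degrees $a\ge3$ and $a+1$. By genericity the forms $\partial x_j$ are independent.

Extend $A_0$ off $Z$ with range in $\ker\partial x$. Then $B(A_0)=O(|x|^{a-1})$. The terms of degree $a-2$ in \eqref{open} show that $F$ is convex in $x$. Hence $a$ is even and $F\ge0$. The zeros of $F(u,\cdot)$ form a subspace along which $F$ is invariant. After a linear change of $x$, depending on $u$, we have $x=(x',x'')$ and $F=F(u,x')>0$ for $x'\neq0$. The polynomials $F_{x'_j}$ are then linearly independent.

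The part of degree $a-1$ of $B(A_0)\ge0$ is odd, so it vanishes. Therefore \eqref{open} gives $B\ge-C|x|^a$. On $\ker\partial x'$ we have
\[
B=\sum_jF_{x'_j}\,\ddb x'_j+\sum_{j,l}\tilde F_{x''_jx''_l}\,\partial x''_j\otimes\db x''_l+O(|x|^a).
\]
The part of degree $a-1$ is again odd, so it vanishes too. Evaluate it on two vectors of $\mathcal D'=TZ\cap\ker\partial x'$ and take imaginary parts. The second sum does not contribute, because $\partial x''$ is purely imaginary on $TZ$. We obtain $d(\partial x_j')=0$ on $\mathcal D'$.

So $\mathcal D'$ is a proper involutive subbundle of $TZ$, and it contains $TZ\cap iTZ$. Lemma~\ref{integrals} gives $I'$ on $X$ with $\ker d I'=\ker\partial x'$ along $Z$.

\emph{Step 4: $I'$ is conserved.}
Choose holomorphic coordinates on $X$ in which the fibers of $\pi$ are parallel to $H'\oplus H''$, and those of $(\pi,I')$ to $H''$. Give weight $a+1$ to $v'\in H'$ and weight $a$ to $v''\in H''$. Let $\Psi(y,\lambda)$ be the mean over the unit ball of
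\[
P(y+\lambda^{a+1}v'+\lambda^av'')-P(y).
\]
As in Step 2, Lemma~\ref{noreturn} applies, now with $C=0$.

Call \emph{mixed} the Taylor terms of $v\mapsto P(y+v)$ which contain both $v$ and $\bar v$. Those of least weight form a plurisubharmonic polynomial which is not pluriharmonic, and so has positive mean. Hence the order of $\Psi(y,\cdot)$ is the least weight of a mixed term. On $Z$ this is $\ge a(a+1)$, since the term of degree $a$ of $P_1$ depends only on $v'$. The same bound therefore holds along the path, up to its last visit to $Z$. In other words, there are no mixed terms of degree $<a$ there, and those of degree $a$ involve only $v'$.

Let $w=w'+w''$ be in the range of $A_t$, in the second case of \eqref{alt}. Apply \eqref{occ} to the mixed derivatives of $P$ of order $a-1$. We get $\partial_w^j\db_w^lP=0$ whenever $j,l\ge1$ and $j+l=a$. The same is then true with $w'$ in place of $w$. So the term of degree $a$ of $\lambda\mapsto P(y+\lambda w')$ is harmonic.

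On the other hand, let $y\in Z$ and $w'\ne0$. Modulo harmonic functions this term is $F(u,dx'(\lambda w'))$. It is nonnegative, homogeneous and not zero, hence not harmonic. By compactness of the unit sphere of $H'$, it is not harmonic for $y$ in our small ball either. We conclude that $w'=0$.

Thus $dI'$ annihilates the range of $A_t$ in both cases of \eqref{alt}, and $\mu$ is carried by one leaf of $\mathcal D'$. This contradicts minimality. Hence $P=2\Re h$ on $X$.

Finally, the conformal martingale $h(\zeta_t)$ has zero real part, so it is constant. Then $h$ is constant on $\operatorname{supp}\mu$, on $Z$ by Step 1, and on $X$ by genericity. So $P=0$ on $X$. The last assertion of the theorem follows by localizing.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Condition \eqref{hyp} implies that $D$ is weakly $k$-convex. So (ii) follows from Theorem~\ref{nec}, and (iii) follows from (i), (ii) and Proposition~\ref{dual}. We prove (i).

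Let $0<\epsilon<1/T_k$ and fix $N$ with $\epsilon+1/N<1/T_k$. By \cite{KZ08}, it suffices to verify the hypothesis of Proposition~\ref{dualw}. Assume that it fails. Then, for a sequence $\delta\to0$, there are $\kappa$-martingales in $\{|r|\le\delta\}$ with variance $V\ge\delta^{2\epsilon}$, contained in neighborhoods which shrink to $z_o$.

Cut such a martingale each time it has moved a distance $\delta^\epsilon$. The expected number of pieces is at most $1+V\delta^{-2\epsilon}\le2V\delta^{-2\epsilon}$. So some piece, conditioned on its past, has variance $\ge\frac13\delta^{2\epsilon}$. Let $U_\delta$ be the ball of radius $2\delta^\epsilon$ around its starting point. Let $R(z,\bar z)$ be a Taylor polynomial of $r$ at this point, of a fixed degree so large that $\|r-R\|_{C^2(U_\delta)}\le\delta^2$.

A \emph{chart} is an injective holomorphic map $\Phi:\B\to U_\delta$. Put
\[
\rho(\Phi)=\sup_\B|\Phi-\Phi(0)|,\qquad
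\Delta(\Phi)=\delta+\sup_{\zeta,\zeta'\in\B}\big|R\big(\Phi(\zeta),\overline{\Phi(\zeta')}\big)\big|.
\]
We call $\Phi$ \emph{$\sigma$-good} if $\Phi(\frac12\bar\B)\cap\{|r|\le\delta\}$ contains a $\kappa$-martingale of variance $\ge\sigma\rho(\Phi)^2$, and \emph{good} if it is $\frac1{20}$-good. The affine chart onto $U_\delta$ is good.

\begin{Lem}\label{good}
If $\Phi$ is $\sigma$-good, there is a good chart $\Phi'$ with $\Delta(\Phi')\le\Delta(\Phi)$ and $\rho(\Phi')\ge c\rho(\Phi)$, where $c>0$ depends only on $\sigma$ and $n$.
\end{Lem}

\begin{proof}
Normalize $\rho(\Phi)=1$. Write the martingale as $\Phi(\zeta_t)$ and let $V\ge\sigma$ be its variance. For $\zeta\in\frac12\bar\B$ consider the ellipsoid
\[
\mathcal E_\zeta=\{v:\sigma|v|^2+|d\Phi(\zeta)v|^2<s^2\}.
\]
By Cauchy's estimates we can fix $s=s(\sigma,n)\le\sqrt\sigma/4$ so that $\Phi$ differs from its affine part by at most $s/100$ on $\zeta+\mathcal E_\zeta$.

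Cut $\zeta_t$ into pieces, letting a piece which starts at $\zeta$ end on exit from $\zeta+\frac12\mathcal E_\zeta$. If a completed piece ends at $\zeta'$, then
\[
\sigma|\zeta'-\zeta|^2+|\Phi(\zeta')-\Phi(\zeta)|^2\ge s^2/5.
\]
Since $\zeta_t$ has variance $\le1$, the expected number of pieces is at most $1+5(\sigma+V)/s^2\le11V/s^2$. So some piece of $\Phi(\zeta_t)$, conditioned on its past, has variance $\ge s^2/12$. Let $\Phi'$ be the composition of $\Phi$ with an affine map of $\B$ onto the corresponding $\zeta+\mathcal E_\zeta$. Then $s/\sqrt{12}\le\rho(\Phi')\le1.01s$, and $\Phi'$ is good.
\end{proof}

For each $\delta$ choose a good chart $\Phi$ which maximizes $\rho^N/\Delta$ up to a factor $2$. Comparison with the affine chart gives
\begin{equation}\label{lower}
\rho^N/\Delta\gtrsim\delta^{\epsilon N}.
\end{equation}

\begin{Lem}\label{flat}
For these charts, $\Delta/\delta$ is bounded.
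\end{Lem}

\begin{proof}
Otherwise $\Delta/\delta\to\infty$ along a subsequence. By Montel's theorem we may assume that $(\Phi-\Phi(0))/\rho$ converges to a holomorphic map $\pi$, and that $R(\Phi(\zeta),\overline{\Phi(\zeta')})/\Delta$ converges to a function $\hat P(\zeta,\bar\zeta')$ holomorphic in both arguments. Then $r\circ\Phi/\Delta$ converges in $C^2_{\rm loc}$ to the real analytic function $P(\zeta)=\hat P(\zeta,\bar\zeta)$.

If $m(\pi_*A)>0$, then $\Phi_*A\in\mathcal C_{\kappa_1}$ for small $\delta$. For this matrix the right side of \eqref{levi} is $O(\rho\Delta)$. Since $\rho\to0$, \eqref{H} holds.

Call \emph{approximant} a conformal martingale in $\frac12\bar\B$ with $\tr A_t\le1$ whose image under $\Phi$ is a $\kappa$-martingale in $\{|r|\le\delta\}$. The laws of the approximants are tight. Let $\mathcal M$ be the closed set of their subsequential weak limits as $\delta\to0$. The elements of $\mathcal M$ are conformal martingales satisfying \eqref{M}. Indeed, the last two conditions of \eqref{M} say that $t-|\zeta_t|^2$ and $|\pi(\zeta_t)|^2-\kappa|\langle\pi(\zeta_t),e\rangle|^2$, for $|e|=1$, are submartingales, and this passes to the limit.

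The family $\mathcal M$ is stable. For (b), stopping is an almost surely continuous operation on paths for all but countably many radii. For (a), we can condition the approximants on any past event which has positive probability and null boundary under the limit law. The past is generated by a refining sequence of finite partitions into events with null boundary. So (a) follows from martingale convergence and the closedness of $\mathcal M$.

Finally, parametrize the martingale which makes $\Phi$ good by the quadratic variation of $\zeta_t$. Its expected duration is then $\le1$. So $\Phi(\zeta_t)/\rho$ has variance $\ge1/40$ at a fixed time, and the same holds in the limit.

Theorem~\ref{trap} now gives $X$ and $\zeta$. Choose a holomorphic embedding $\psi:\B\to\frac34\B$ with $\psi^{-1}(X)=\{v''=0\}$, where $v=(v',v'')$, and take $\zeta$ inside $\psi(\frac14\B)$. For $0<\eta<1$ put $\psi_\eta(v)=\psi(v',\eta v'')$. Since $P=0$ on $X$, we have $\hat P(\zeta,\bar\zeta')=0$ for $\zeta,\zeta'\in X\cap\psi(\B)$. Hence, as $\delta\to0$,
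\[
\Delta(\Phi\circ\psi_\eta)\le(C\eta+o(1))\Delta .
\]

There are $p_0,c_0,t_0>0$ such that, with probability $\ge p_0$, we have $|\pi(\zeta_t)-\pi(\zeta_0)|>c_0$ at some time $t\le t_0$ before $\zeta$ leaves $X$. With the open set $\psi_\eta(\frac12\B)$ in place of $X$, this is an open condition on paths. So for each $\eta$ and small $\delta$ the approximants satisfy it with probability $\ge p_0/2$. Stop them on exit from this set. By Doob's inequality their images under $\Phi$ have variance $\ge\sigma\rho^2$, where $\sigma>0$ is \emph{independent of $\eta$}.

Thus $\Phi\circ\psi_\eta$ is $\frac\sigma4$-good and $\rho(\Phi\circ\psi_\eta)\ge\frac12\sqrt\sigma\rho$. Lemma~\ref{good} gives a good chart $\Phi'$ with
\[
\rho(\Phi')\ge c\rho,\qquad\Delta(\Phi')\le(C\eta+o(1))\Delta,
\]
where $c$ and $C$ do not depend on $\eta$. For small $\eta$, this contradicts the choice of $\Phi$.
\end{proof}

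We can now conclude. Let $s_k$ be the maximum over $\frac12\bar\B$ of the $k$-th largest singular value of $d\Phi$. If $\Phi_*A\in\mathcal C_\kappa$, then
\[
\tr\Phi_*A\le(k-1)\|\Phi_*A\|+s_k^2\tr A\le\tfrac{k-1}\kappa\tr\Phi_*A+s_k^2\tr A .
\]
Integrating along the martingale which makes $\Phi$ good, we get $s_k\gtrsim\rho$. By Cauchy's estimates, the restriction of $\Phi$ to a suitable affine $k$-plane provides a $k$-ball of radius $\gtrsim\rho$. On this ball $|r|\lesssim\delta$ by Lemma~\ref{flat}, while $\rho\gtrsim\delta^{\epsilon+1/N}$ by \eqref{lower}. Therefore $T_k\ge(\epsilon+1/N)^{-1}$, contrary to the choice of $N$. \qed

\section{Proof of Theorem~\ref{nec}}

As in \cite{C83}, we compare two bounds for a high normal derivative. The holomorphic functions used there need not exist on $D$. We replace them by a Koszul cocycle, built from a weight in the sense of \cite{A03}.

By Lemma~\ref{up} the estimate holds in all degrees $\ge k$ on a neighborhood $U$ of $z_o$. Let $G=(\Box+1)^{-1}$. In these degrees the regularity theorem of \cite{KN65} (see also \cite{K79}) gives
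\begin{equation}\label{KN}
\|\chi G\beta\|_{s+2\epsilon}\lesssim\|\chi'\beta\|_s+\|\beta\|,\qquad s\ge0,
\end{equation}
for fixed cut-off functions in $U$ with $\chi'=1$ near $\operatorname{supp}\chi$. For a compact set $S$ close to $z_o$, let $S_\eta$ be its $\eta$-neighborhood in $D$.

\begin{Lem}\label{pseudo}
If $\beta$ has degree $\ge k$ and vanishes on $S_{2\eta}$, then
\[
\|G^i\beta\|_{H^j(S_\eta)}\le C_{ij}\,\eta^{-j/\epsilon-2}\|\beta\| .
\]
\end{Lem}

\begin{proof}
We use the method of \cite{CGT82}. Multiplication by a smooth function $\chi$ preserves the domain of the selfadjoint operator $\db+\db^*$, and the commutator is bounded by $C|d\chi|$. So $\cos(t\sqrt\Box)$ has finite speed of propagation.

Cutting off the Fourier transform, write $(1+\lambda^2)^{-i}=m_1(\lambda)+m_2(\lambda)$. Here both terms are even, $\hat m_1$ is supported in $[-c\eta,c\eta]$, and $|m_2(\lambda)|\le C_N(1+\eta|\lambda|)^{-2N}$ for all $N$. Then $m_1(\sqrt\Box)\beta=0$ on $S_\eta$. Also $m_2(\sqrt\Box)\beta=G^N\beta'$ with $\|\beta'\|\lesssim\eta^{-2N}\|\beta\|$. Take $N=\lceil j/2\epsilon\rceil$ and iterate \eqref{KN}.
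\end{proof}

\begin{proof}[Proof of Theorem~\ref{nec}]
Suppose that $T>1/\epsilon$. We drop the index $\nu$. Put $\delta=\rho^T$ and $\eta=\rho^{1+\gamma}$, where $\gamma>0$ and $(1+\gamma)/\epsilon<T$.

We may assume that $\partial r(z_o)=dz_n$. Since $T>1$, Taylor's formula shows that $\partial r=o(1)$ on the tangent space of the ball at its center. Move the center to $0$ and rotate the first $n-1$ variables. Then the ball contains a graph $z''=h(z')$ over $\{z'\in\C^k:|z'|<c\rho\}$. We replace $h$ by a Taylor polynomial of fixed degree, with an error $\le\delta^2$ for $|z'|\le\eta$. Write
\[
z''-h(z')=(s,t)\in\C^{n-k-1}\times\C .
\]
Then $(z',s,t)$ are global holomorphic coordinates. The set
\[
S=\{|z'|\le\eta,\ s=0,\ t=-2\delta\}
\]
lies in $D$. Moreover $|t-2\delta|\gtrsim\delta$ on $\bar D\cap\{|z'|\le\delta^2,\ |s|\le\delta^2\}$.

Adjoin to the $d\bar z_j$ anticommuting generators $e_1,\dots,e_{n-k-1}$ of degree $-1$. Let $\iota$ be the antiderivation with $\iota e_j=s_j$, and put $\nabla=\db+\iota$, so that $\nabla^2=0$. Let $\chi_0(s)$ be a cut-off at scale $\delta^2$, supported in $|s|\le\delta^2$ and equal to $1$ near $0$. Set
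\[
b=|s|^{-2}\sum\bar s_je_j,\qquad g=\chi_0+\db\chi_0\wedge b\wedge\sum_{i\ge0}(-\db b)^i ,
\]
and $g=1$ if $k=n-1$. From $\nabla b=1+\db b$ we get $\nabla g=0$. Let $a$ be a bump function of integral $1$ in the unit ball of $\C^k$, and let $\chi_1$ be a fixed cut-off equal to $1$ near $z_o$. Define
\[
\alpha=\chi_1\Big(\frac\delta{t-2\delta}\Big)^l\delta^{-4k}a(z'/\delta^2)\,d\bar z_1\wedge\dots\wedge d\bar z_k\wedge g .
\]

We first fix a large integer $J$, then take $l$ and $M$ large in terms of $J$. Below, the exponents $C$ are independent of $J,l,M$; the implicit constants and $c$ are not. Call $\beta$ \emph{tame} if $\|\beta\|\lesssim\delta^{-C}$. Call it \emph{regular near} $S'\subset S$ if moreover
\[
\|\beta\|_{H^j(S'_{c\eta})}\lesssim\delta^{-C}\eta^{-j/\epsilon}
\]
for all $j$ up to a bound which can be made as large as we please by the choice of $l$ and $M$. The form $\alpha$ is tame. The form $\nabla\alpha$ is regular near $S$, because $|t|\gtrsim1$ on its support.

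Let $K=\db^*(G+\dots+G^M)$, acting on coefficients. On the domain of $\db$ we have $1=\db K+K\db+G^M$. By \eqref{KN}, $G^M$ takes tame forms of degree $\ge k$ to forms regular near $S$. The operators $\iota$ and $K$ preserve tameness, and regularity near any $S'$, the latter in degrees $\ge k$. For $K$ this is seen by splitting $\beta$ with a cut-off at scale $c\eta$, and applying \eqref{KN} to one part and Lemma~\ref{pseudo} to the other.

Put $\alpha_0=\alpha$ and $\alpha_{i+1}=\alpha_i-\nabla K\alpha_i$. These have total degree $k$, so their coefficients are forms of degree $\ge k$. Since $\nabla\alpha_i=\nabla\alpha$,
\[
\alpha_{i+1}=-(K\iota+\iota K)\alpha_i+K\nabla\alpha+G^M\alpha_i .
\]
The operator $K\iota+\iota K$ lowers the number of factors $e_j$. Hence $\alpha_n$ is regular near $S$. We have $\alpha=\nabla\beta+\alpha_n$ with $\beta=\sum_{i<n}K\alpha_i$. The form $\beta$ is regular near $S'=S\cap\{|z'|\ge\eta/2\}$, since $\alpha$ vanishes on $S'_{c\eta}$.

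Let $\chi(z')$ be a cut-off at scale $\eta$, supported in $|z'|\le\eta$ and equal to $1$ for $|z'|\le\eta/2$. For any $\omega$ let $\omega^0$ be its part without factors $e_j$, and put
\[
\ell(\omega)=\int_S\chi\,\partial_{z_n}^J\omega^0\wedge dz_1\wedge\dots\wedge dz_k .
\]
Direct computation gives $|\ell(\alpha)|\gtrsim\delta^{-J}$. We have $\ell(\iota\beta)=0$, since $s=0$ on $S$ and $s$ does not depend on $z_n$. By Stokes' formula, $\ell(\db\beta)$ involves only $\beta$ on $S'$. Sobolev's lemma now yields
\[
\delta^{-J}\lesssim|\ell(\db\beta)|+|\ell(\alpha_n)|\lesssim\delta^{-C}\eta^{-J/\epsilon}.
\]
Letting $\rho\to0$ we get $TJ\le TC+J(1+\gamma)/\epsilon$. This is false for large $J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mixed}]
The Levi form is $(-a_{i\bar j})\oplus(b_{i\bar j})$, so $D$ is $(q_o+p)$-pseudoconvex. Since $a\ge0$, Theorem~\ref{nec} applies to the products of $p$-balls of the slice with balls in the $z'$-space. This excludes $\epsilon>1/T_p$.

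Let $\epsilon<1/T_p$. Write $u=\sum_Id\bar z'_I\wedge u_I$, where $u_I$ contains only $d\bar z''$ and $\db r$ and has degree $\ge p$. The slices $z'=\text{const}$ are translates of one another, and $u_I$ satisfies the boundary condition on each of them. The slice operator $\db$ involves only the $\bar L_j$ with $j>q_o$. The slice operator $\db^*$ differs from a component of $\db^*u$ by terms in $u$ and $L_ju$, $j\le q_o$. So by \eqref{basic} the integral in $z'$ of the slice energies of $u_I$ is $\lesssim Q(u)$.

Theorem~\ref{main} and Lemma~\ref{up} then bound $\epsilon$ derivatives of $u$ in the direction of $\operatorname{Im}z_n$. This direction and the fields in \eqref{basic} form an elliptic system, and the full estimate follows.
\end{proof}

\section{Proof of Theorem~\ref{counter}}

Like Bloom \cite{B81}, we square the defining function of a Levi nondegenerate hypersurface. We take for it the tube over a minimal surface. Put $x_j=\Re z_j$, $x=(x_1,x_2,x_3)$ and
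\[
g=x_3-\arctan\frac{x_2}{1+x_1},\qquad r=x_4+g^2e^{A|x|^2},
\]
where $A$ is a large constant. Let $D=\{r<0\}$ near $z_o=0$. The level surfaces of $g$ in $\mathbb R^3$ are helicoids. So the Hessian of $g$ is traceless and nondegenerate on $\ker dg$.

Up to a positive factor, the Levi form is the Hessian of $g^2e^{A|x|^2}$, taken in a metric $1+O(g^2)$ on $\mathbb R^3$. Decompose it along $\ker dg$ and its normal. In a neighborhood of $0$ depending on $A$, we have the following, with $C$ independent of $A$.
\begin{itemize}
\item The normal entry is $\ge1$, and the mixed entries are bounded by $C|g|$.
\item The block on $\ker dg$ is $2ge^{A|x|^2}\operatorname{Hess}g+g^2\operatorname{Hess}e^{A|x|^2}$, and its trace is $\ge3Ag^2$.
\end{itemize}
Hence $\lambda_1+\lambda_2$ is at least a positive multiple of $(3A-C')g^2$, which is $\ge0$ for large $A$. Also $\lambda_2\gtrsim|g|$.

Suppose that $|r|\le\rho^T$ on $2$-balls of radii $\rho\to0$, with $T>12$. Rescale them to unit size. By interpolation, the derivatives of order $\le2$ of the restriction of $r$ are $O(\rho^{T/2})$ on a smaller ball. So $\lambda_2\lesssim\rho^{T/2-2}$, and $|g|\lesssim\rho^{T/2-2}$ there. Interpolating again, we see that $\partial g$ and $\ddb g$ are $O(\rho^{T/4-3})=o(1)$ on unit tangent vectors at the center. In the limit, $\ddb g$ vanishes on the $2$-plane $\ker\partial r\cap\ker\partial g$, which is false. Thus $T_2\le12$. The same argument excludes complex surfaces in $\partial D$ near $0$.

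Finally, choose the frame so that $L_1,L_2$ annihilate $r$ and $g$, and let $\omega_j$ be the dual forms. Then $L_jz_4=O(g^2)$ for $j=1,2$. For a cut-off $\chi$ equal to $1$ near $0$, the forms
\[
u_\tau=\chi\,e^{\tau z_4}\,\bar\omega_1\wedge\bar\omega_2
\]
belong to $D_{\db^*}$ and satisfy $|\db u_\tau|+|\db^*u_\tau|\lesssim(1+\tau g^2)e^{\tau r-\tau g^2}$. Using $r$ and $g$ as coordinates, we find
\[
Q(u_\tau)\lesssim\tau^{-3/2}\lesssim\|u_\tau\|^2 .
\]
The forms $u_\tau/\|u_\tau\|$ tend weakly to $0$ as $\tau\to\infty$. By Rellich's lemma they are unbounded in every $H^\epsilon$, so no subelliptic estimate holds. \qed

\end{document}
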